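\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{satz}{Theorem}
\newtheorem{introcor}[satz]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newenvironment{pf}[1][Proof]{\noindent{\it #1.}\ }{\hfill$\blacksquare$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Sn}{\mathbb{S}^{n-1}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\Red}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\begin{document}

\begin{center}
{\Large\bf Minkowski Valuations without Continuity}
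\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\footnotesize {\bf Abstract.} Every translation invariant and $\SO(n)$ equivariant Minkowski valuation on convex polytopes is shown to be, up to translations, a sum of convolutions of flag area measures with uniquely determined integrable functions. No regularity of any kind is assumed. The representation of continuous Minkowski valuations due to Schuster and Wannerer is the special case in which these functions are zonal. The proof rests on a classification of locally bounded valuations with values in spaces of spherical harmonics.
\end{quote}

\section{Introduction}

Let $\K^n$ be the set of convex bodies (non-empty compact convex sets) in $\R^n$ with the Hausdorff metric, and let $\Po^n\subseteq\K^n$ be the set of polytopes. A map $\phi$ from $\K^n$ or $\Po^n$ to an Abelian semigroup is a \emph{valuation} if
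\[\phi(K)+\phi(L)=\phi(K\cup L)+\phi(K\cap L)\]
for all $K,L$ in its domain with convex union. By Hadwiger's theorem \cite{Had}, the intrinsic volumes $V_0,\dots,V_n$ span the continuous rigid motion invariant real valuations on $\K^n$.

Valuations with values in $\K^n$, under Minkowski addition, are called \emph{Minkowski valuations}. Their study goes back to Schneider \cite{Sch74} and Ludwig \cite{Lud}. Following work of Kiderlen \cite{Kid} and Schuster \cite{Schu}, Schuster and Wannerer found the representation below. We write $h_K$ for the support function and $S_i(K,\cdot)$ for the area measures of $K$. Functions and measures on $\Sn$ are \emph{zonal} if they are invariant under the rotations fixing the basis vector $e_n$, and \emph{centered} if they are orthogonal to all linear functions. In this introduction, $n\geq3$.

\begin{satz}[\cite{SW}]\label{thmSW}
For every continuous, translation invariant, and $\SO(n)$ equivariant Minkowski valuation $\Phi$ on $\K^n$ there are unique $c_0,c_n\ge0$ and unique centered zonal measures $\mu_1,\dots,\mu_{n-1}$, the last one with a continuous density, such that
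\[h_{\Phi K}=c_0+\sum_{i=1}^{n-1}S_i(K,\cdot)*\mu_i+c_nV_n(K),\qquad K\in\K^n.\]
\end{satz}

This result has since been sharpened in two directions. The regularity of the $\mu_i$ was improved by Dorrek \cite{Dor} and by Brauner and Ortega-Moreno \cite{BO1} for homogeneous $\Phi$, and by Knoerr \cite{Kno1} in general (see also \cite{BHO}). Very recently, Brauner and Ortega-Moreno \cite{BO2} determined which $\mu_i$ occur when $\Phi$ is weakly monotone or of degree $n-1$. In all of these results $\Phi$ is continuous.

In this article we drop continuity and assume nothing in its place. The appropriate domain is then $\Po^n$, as in Ludwig's characterization of the projection body \cite{Lud}. Indeed, on $\K^n$ there are examples of a quite different nature, such as the ball whose radius is the affine surface area of $K$. On polytopes, too, area measures no longer suffice. For instance, one may add up the unit balls of the direction spaces of all $i$-faces of $P$, weighted by the volumes and external angles of these faces.

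To describe such maps, let $\mathbb F_i$, $1\le i\le n-1$, be the manifold of \emph{flags} $(E,v)$, where $E$ is an $i$-dimensional linear subspace and $v\in\Sn\cap E^\perp$. The \emph{flag area measure} of $P\in\Po^n$ (cf.\ \cite{HHW}) is given by
\[\int_{\mathbb F_i}\zeta\,d\Omega_i(P)=\sum_{\dim F=i}V_i(F)\int_{N(P,F)\cap\Sn}\zeta(L(F),v)\,d\Ha^{n-i-1}(v).\]
Here $F$ runs through the faces of $P$, and $L(F)$ and $N(P,F)$ are the direction space and the normal cone of $F$. Let $H_i\subseteq\SO(n)$ be the stabilizer of the flag $\bar\xi=(\spn\{e_1,\dots,e_i\},e_n)$. For an $H_i$ invariant $f\in L^1(\Sn)$ and a flag $\xi=\vartheta\bar\xi$ we put $f_\xi=\vartheta f$, and for a finite signed measure $\mu$ on $\mathbb F_i$ we define
\[\mu*f=\int_{\mathbb F_i}f_\xi\,d\mu(\xi)\in L^1(\Sn).\]
If $f$ is zonal, then $\Omega_i(P)*f=\binom{n-1}{i}S_i(P,\cdot)*f$.

Uniqueness requires a normalization. We call $f$ \emph{reduced} if it is centered and orthogonal to all functions $u\mapsto u_n^k\,q(u_1,\dots,u_{n-1})$, where $k\geq 0$ and $q$ is a harmonic quadratic form. Centered zonal functions are reduced. Finally, let $s(K)$ be the Steiner point of $K$, let $\Box=\mathrm{Id}+\frac1{n-1}\Delta_{\Sp}$, and call a map on $\Po^n$ \emph{locally bounded} if it is bounded on the polytopes contained in any given ball.

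\begin{satz}\label{main1}
For every translation invariant and $\SO(n)$ equivariant Minkowski valuation $\Phi:\Po^n\to\K^n$ there are unique $c_0,c_n\ge0$ and unique reduced $H_i$ invariant functions $f_i\in L^1(\Sn)$, $1\le i\le n-1$, such that
\begin{equation}\label{mainform}
h_{\Phi P-s(\Phi P)}=c_0+\sum_{i=1}^{n-1}\Omega_i(P)*f_i+c_nV_n(P),\qquad P\in\Po^n.
\end{equation}
Each $\Box f_i$ is a finite signed measure, and $f_{n-1}$ is Lipschitz. If $\Phi$ is locally bounded, then $s(\Phi P)=0$ for all $P$.
\end{satz}

\begin{introcor}\label{maincor}
In Theorem \ref{main1}, the map $P\mapsto\Phi P-s(\Phi P)$ is automatically continuous on $\Po^n$. It extends continuously to $\K^n$ if and only if all $f_i$ are zonal.
\end{introcor}

Thus Theorem \ref{main1} contains Theorem \ref{thmSW}, which is not used in the proof. The examples at the end of Section 6 show that the translation in (\ref{mainform}) is needed, that $\Box f_i$ need not be a function, and that every smooth reduced $H_i$ invariant function occurs up to an additive constant. Like Theorem \ref{thmSW}, our result is a representation theorem. It does not determine the exact cone of those $f_i$ for which (\ref{mainform}) is convex, a problem that is open already for continuous $\Phi$ (see \cite{BO2}).

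Behind Theorem \ref{main1} lies a complete classification of valuations with values in the space $\Ha^n_k$ of spherical harmonics of degree $k$, or equivalently in traceless symmetric tensors.

\begin{satz}\label{main2}
A map $\phi:\Po^n\to\Ha^n_k$ is a locally bounded, translation invariant, and $\SO(n)$ equivariant valuation if and only if
\[\phi(P)=c_0+\sum_{i=1}^{n-1}\Omega_i(P)*f_i+c_nV_n(P)\]
with reduced $H_i$ invariant $f_i\in\Ha^n_k$ and constants $c_0,c_n$ which vanish unless $k=0$. These data are uniquely determined.
\end{satz}

The closest earlier results are those of Hug and Schneider \cite{HS} and of Knoerr \cite{Kno2}. The valuations in Theorem \ref{main2} are built from the generalized Minkowski tensors of \cite{HS}, whose local versions are characterized there among locally defined tensor measures. Knoerr proved Hadwiger's theorem for \emph{measurable} valuations on polytopes and studied measurable equivariant simple valuations of degree $1$. The corresponding question of McMullen and Schneider \cite[Problem 15.4]{MS} for non-negative real valuations is recorded as open in \cite{Kno2}. It is the case of Theorem \ref{main1} in which all $\Phi P$ are balls, so we have to prove it along the way (Proposition \ref{scalar}). Obstructions to the continuous extension of sums over faces are known from \cite{HHW,HS,Wan}.

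The main difficulty is that no measurability is available, so that one cannot average over $\SO(n)$. In degree $1$ we show that a bounded equivariant valuation is bounded by the total variation of $\Omega_1$, and that all its Hahn--Banach extensions are continuous along rotations. Higher degrees are reduced to degree $1$ in a subspace by dissections into prisms.

\section{Preliminaries}

From now on $n\ge2$ unless stated otherwise, since we have to pass to subspaces. The unit ball is $B$, and $C$ denotes constants that depend only on the dimension. A \emph{polynomial} is the restriction of a polynomial to $\Sn$. The inner product $\langle\cdot,\cdot\rangle$, the norms $\|\cdot\|_p$, and densities of measures on $\Sn$ refer to the invariant probability measure. The orthogonal projection onto $\Ha^n_k$ is $\pi_k$.

The kernel of $\Box$ is $\Ha^n_1$, and $\Box h_K=S_1(K,\cdot)\ge0$ up to normalization. The Green function of $\Box$ (Berg's function \cite{Berg}) and its gradient are integrable. Hence, for smooth centered $f$,
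\begin{equation}\label{elliptic}
\|f\|_1+\|\nabla f\|_1\le C\|\Box f\|_1 .
\end{equation}
For $n=2$ the norms on the left may be replaced by supremum norms.

Next we recall some facts about a translation invariant valuation $\phi$ on $\Po^n$ with values in a real vector space (see \cite{McM77}, \cite[Chapter 6]{Sch}). None of them needs regularity. We call $\phi$ \emph{simple} if it vanishes on lower dimensional polytopes, and we say that $\phi$ has \emph{degree} $i$ if $\phi(rP)=r^i\phi(P)$ for all \emph{rational} $r\ge0$.

\begin{itemize}
\item[(V1)] The valuation $\phi$ satisfies the inclusion-exclusion principle. If $\phi$ is simple and $\sum c_j1_{P_j}=0$ almost everywhere, with integers $c_j$, then $\sum c_j\phi(P_j)=0$.
\item[(V2)] We have $\phi=\phi_0+\dots+\phi_n$ with $\phi_i$ of degree $i$. Each $\phi_i(P)$ is a fixed linear combination of the values $\phi(\frac jnP)$, $0\le j\le n$. A valuation of degree $1$ is Minkowski additive. If, in addition, it is real valued and locally bounded below, then it is homogeneous for all real $r\ge0$.
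\item[(V3)] If $\phi$ has degree $1$, then $\sum_F(-1)^{\dim F}\phi(F)=-\phi(-P)$, where $F$ runs through all non-empty faces of $P$. If $\phi$ is also simple, this gives $\phi(-P)=(-1)^{n-1}\phi(P)$.
\end{itemize}

An \emph{orthoscheme} is a translate of a simplex $\conv\{0,a_1,a_1+a_2,\dots,a_1+\dots+a_n\}$ with pairwise orthogonal $a_j\neq0$. The indicator function of any polytope is, almost everywhere, an integer combination of indicator functions of orthoschemes. If $T$ is an orthoscheme, then $2T$ can be dissected into two translates of $T$ and orthogonal products of lower dimensional polytopes \cite{Had}.

In dimension three we use two more results. Sydler's theorem \cite{Syd} states that polyhedra in $\R^3$ with equal volumes and equal Dehn invariants $\sum_FV_1(F)\otimes\theta_F\in\R\otimes(\R/\pi\mathbb Z)$ are equidecomposable. Here $\theta_F$ is the dihedral angle at the edge $F$. Skof's theorem \cite{Skof} states that if $g(a+b)-g(a)-g(b)$ is bounded for $a,b,a+b\in[0,c)$, then $g$ differs on $[0,c)$ from an additive function on $\R$ by a bounded function.

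\section{Flag Area Measures and Generating Functions}

The map $\Omega_i$ is a translation invariant and $\SO(n)$ equivariant valuation of degree $i$ (cf.\ \cite{HHW,HS}), and its total mass is a constant multiple of $V_i$. For fixed $\mu$, the map $f\mapsto\mu*f$ commutes with $\pi_k$ and $\Box$. Let
\[\X=\{\Omega_1(P)-\Omega_1(Q):P,Q\in\Po^n\}.\]
Since $\Omega_1$ is Minkowski linear and determines a polytope up to translation, $\X$ is a vector space. Every locally bounded translation invariant valuation of degree $1$ induces a linear map on $\X$, which we denote by the same letter.

\begin{lem}\label{summand}
If $x\in\X$ and $|x|\le\Omega_1(Q)$, then $\Omega_1(Q)+x=\Omega_1(R)$ for a Minkowski summand $R$ of $2Q$. Moreover, $\Omega_j(R)\le\Omega_j(2Q)$ for $1\le j\le n-1$.
\end{lem}

\begin{pf}
By Shephard's criterion \cite[Theorem 3.2.11]{Sch}, $\Omega_1(P')\le\Omega_1(P)$ implies that $P'$ is a summand of $P$. Applying this twice gives $R$. If $F$ is a $j$-face of $R$, then for almost every $v\in N(R,F)$ the face of $2Q$ with normal $v$ has dimension $j$ and contains a translate of $F$.
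\end{pf}

For $u\in\Sn$ we write $t=u_n$ and $z^2=u_1^2+\dots+u_i^2$. The sets where $t$ is constant are the \emph{parallels}. If $n\ge3$ and $(n,i)\ne(3,1)$, then the $H_i$ invariant polynomials are the polynomials in $t$ and $z^2$. For $(n,i)=(3,1)$ the generator $u_1u_2$ has to be added, and for $n=2$ the group $H_1$ is trivial.

For $1\le i\le n$ let $U_i=\spn\{e_i,\dots,e_n\}$, with unit sphere $\Sp(U_i)$, and let $I$ be the unit cube in $U_i^\perp$. Suppose that $\phi$ is a translation invariant valuation whose values are functions on $\Sn$, and let $T\subseteq U_i$ be a polytope. By (V2), applied in $U_i^\perp$, $\phi(rI+T)$ is a polynomial of degree at most $i-1$ in $r\in\mathbb N$. We put
\[\phi^{U_i}(T)=\lim_{r\to\infty}r^{1-i}\,\phi(rI+T)\big|_{\Sp(U_i)}.\]
This is a fixed linear combination of the values at $r=0,\dots,i-1$. It is a translation invariant valuation in $U_i$, and it has degree $1$ if $\phi$ has degree $i$. The construction is a polytopal version of the dimension reduction in \cite{BO2}. Only the faces $rI+F$ contribute to the top coefficient of $\Omega_j(rI+T)$, and they have the same normal cones as the faces $F$ of $T$ have in $U_i$. Hence, for continuous $f$ and $i\le j\le n-1$,
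\begin{equation}\label{product}
(\Omega_j*f)^{U_i}=\Omega_{j-i+1}*\big(f|_{\Sp(U_i)}\big),
\end{equation}
where the right hand side is formed in $U_i$. For $j<i$, the left hand side is a constant which does not depend on $T$.

We call an $H_i$ invariant function $f$ \emph{null} if $\Omega_i(P)*f=0$ for all $P\in\Po^n$.

\begin{lem}\label{null}
Let $f$ be a null $H_i$ invariant polynomial. If $n\geq3$, then on each parallel with $|t|<1$ it agrees with a quadratic form in $u_1,\dots,u_{n-1}$. If $f$ is zonal or $n=2$, then $f$ is linear.
\end{lem}

\begin{pf}
By (\ref{product}), $p=f|_{\Sp(U_i)}$ is null in degree $1$. For the first claim we may assume that $d=n-i\ge2$. Fix $u,v\in\Sp(U_i)$ and put $\kappa(a)=|a|^2p_{(\R a,v)}(u)$ for $a\in U_i\cap v^\perp$. Given a basis $a_1,\dots,a_d$ of this space, let $Z=\sum_j[-a_j,a_j]$ and $Z_\eps=\conv(Z\cup\{\eps v\})$.

For $w\perp v$ we have $h_{Z_\eps}(v+w)=\max\{\eps,\sum_j|a_j\cdot w|\}$. Consider the cross-polytope $\{v+w:\sum_j|a_j\cdot w|\le\eps\}$. The normal cones of the $2^d$ new edges of $Z_\eps$ are spanned by its facets. The normal cones of the edges parallel to $a_j$ lose the cone spanned by its section with $a_j^\perp$. Therefore
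\[\lim_{\eps\to0}\eps^{1-d}\big((\Omega_1(Z_\eps)-\Omega_1(Z))*p\big)(u)=\frac{\sum_{\pm}\kappa(\pm a_1\pm\dots\pm a_d)-2^d\sum_j\kappa(a_j)}{(d-1)!\,|\det(a_1,\dots,a_d)|}.\]
The left hand side is zero. Letting $a_3,\dots,a_d\to0$, we see that the continuous function $\kappa$ satisfies the parallelogram law, so it is a quadratic form. Now take $v=e_n$ and $u\in\spn\{e_i,e_n\}$, and rotate $a$ in $\spn\{e_i,e_{i+1}\}$. It follows that $f$ is a quadratic form on a circle which meets all $H_i$ orbits in the given parallel. This proves the first claim.

If $f$ is zonal or $n=2$, then $S_1(T,\cdot)*p=0$ for all polytopes $T\subseteq U_i$, and hence for all convex bodies. The measures $S_1(T,\cdot)$ span all harmonics of degree $k\ne1$, so $p$ and $f$ are linear.
\end{pf}

\begin{lem}\label{reduce}
Every $H_i$ invariant polynomial $f$ is, in exactly one way, the sum of a reduced $H_i$ invariant polynomial $\Red f$ and a null polynomial. The map $\Red$ commutes with all $\pi_k$, and $\|\Red f\|_1\le C\|f\|_1$. A reduced null function in $L^1(\Sn)$ is zero.
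\end{lem}

\begin{pf}
By Lemma \ref{null}, a reduced null polynomial is zero. The projections $\pi_k$ preserve null functions. They also preserve reduced functions, since they commute with the rotations fixing $e_n$. This gives uniqueness, the commutation, and the last claim.

Linear $H_i$ invariant functions are null, because area measures are centered. So for $i=n-1$ we take $\Red f=f-\pi_1f$. Let $d=n-i\ge2$, and let $\nu$ be a smooth tangent vector field on $\Sn$. Denote by $\zeta(E,v)$ the divergence on $\Sn\cap E^\perp$ of the projection of $\nu$ to $E^\perp$. Then $\int\zeta\,d\Omega_i(P)=0$ (this device is also used in \cite{BO2}). Indeed, by the divergence theorem the integral is a sum of boundary terms over the normal cones of the $(i+1)$-faces $G$. These cancel, since $\sum_{F\subset G}V_i(F)w_F=0$ for the outer unit normals $w_F$ of the facets $F$ of $G$.

Let $b$ be a polynomial in one variable and $\beta(t)=\int_0^tb$. The choice $\nu(v)=\beta(u\cdot v)(u-(u\cdot v)v)$ shows that
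\begin{equation}\label{nullker}
b(t)(1-t^2-z^2)-(d-1)\,t\beta(t)
\end{equation}
is null. For $n=3$, the choice $\nu(v)=\beta(u\cdot v)\,u\times v$ shows that $b(t)u_1u_2$ is null.

On each parallel, take the component of $f$ in the harmonics of degree $2$. This gives a function $b(t)q$, where $q=1-t^2-z^2-\frac{d-1}{n-1}(1-t^2)$, plus a null term $b_1(t)u_1u_2$ if $n=3$. Both terms have $L^1$ norm at most $C\|f\|_1$. By (\ref{nullker}), $bq$ differs by a null polynomial from the zonal polynomial $(d-1)\big(t\beta-\frac{1-t^2}{n-1}b\big)$. The latter has norm at most $C\|bq\|_1$, because Fubini's theorem gives
\[\int_{-1}^1|t\beta(t)|(1-t^2)^{\frac{n-3}2}dt\le\frac1{n-1}\int_{-1}^1|b(t)|(1-t^2)^{\frac{n-1}2}dt.\]
We obtain $\Red f$ by making this replacement, dropping $b_1u_1u_2$, and subtracting the linear part.
\end{pf}

\section{Auxiliary Results about Valuations of Degree One}

In this section $G=\SO(n)$, and a unit vector $e$ also stands for the line it spans. A \emph{wall} is a measure $\delta_e\otimes\Ha^{n-2}|_A$ on $\mathbb F_1$, where $A$ is the intersection of $\Sn$ with an $(n-1)$-dimensional simplicial cone in $e^\perp$. Let $\Y\supseteq\X$ be the span of all walls, with the total variation norm $\|\cdot\|$. An element $y\in\Y$ is given by step functions $y_e$ on finitely many great spheres $\Sn\cap e^\perp$.

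Let $y_e^\eps(v)$ be the essential supremum of $|y_e|$ on the $\eps$-neighborhood of $v$, and let $y^\eps$ be the measure $\sum_ey_e^\eps\,\Ha^{n-2}$ on $\Sn$. For a probability measure $m$ on $G$ we define
\[\|y\|_m=\lim_{\eps\to0}\Big\|\int_Gg\,y^\eps\,dm(g)\Big\|_\infty\in[0,\infty].\]
Here $\|\cdot\|_\infty$ is the essential supremum of the density, and $\infty$ if there is no density. This is a seminorm on the subspace where it is finite. If $m$ has a continuous density, then $\|y\|_m\le\|m\|_\infty\|y\|$, and $y^\eps$ may be replaced in the definition by the image of $|y|$ on $\Sn$.

The first lemma says that averages of rotated walls fit into the normal fan of a polytope of controlled size.

\begin{lem}\label{dominate}
If $\|y\|_m<M$, then there are $g_1,\dots,g_r\in\operatorname{supp}m$ and a polytope $Q\subseteq CMB$ such that $\frac1r\sum_lg_l|y|\le\Omega_1(Q)$.
\end{lem}

\begin{pf}
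Let $y\neq0$ and fix a small $\eps$ with $\|\int g\,y^{2\eps}dm(g)\|_\infty<M$. Choose $g_l\in\operatorname{supp}m$ such that $\frac1r\sum g_ly^{2\eps}$ is weakly so close to $\int g\,y^{2\eps}dm(g)$ that every ball of radius $5\eps$ has measure at most $CM\eps^{n-1}$.

For each $e$, cover $\Sn\cap e^\perp$ by the discs of radius $\eps$ around the points $v$ of a maximal $\eps$-separated set, and give these discs the weights $y_e^\eps(v)$. The concentric discs of radius $\eps/2$ are disjoint, and on each of them $y_e^{2\eps}$ is at least the weight. After rotating and averaging, we obtain finitely many discs $D_j\subseteq e_j^\perp$ with centers $v_j$ and weights $c_j>0$ such that
\[\frac1r\sum_lg_l|y|\le\sum_jc_j\,\delta_{e_j}\otimes\Ha^{n-2}|_{D_j},\qquad\sum_{|v_j-v|\le4\eps}c_j\le CM\eps\quad\text{for all }v\in\Sn.\]
(In this proof the $e_j$ are arbitrary unit vectors.) Round the weights up to multiples of $c=\min c_j$ and repeat discs, so that all weights equal $c$. By greedy coloring, the discs fall into at most $CM\eps/c$ classes, in each of which the centers are more than $4\eps$ apart.

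For one class let $R=\conv\{v_j\pm\eps e_j\}\subseteq2B$. Let $w\in D_j$, let $l\neq j$ belong to the class, and put $\rho=|w-v_l|\ge3\eps$. Then
\[w\cdot(v_l\pm\eps e_l)\le1-\tfrac12\rho^2+\eps\rho<1-\tfrac12\eps^2\le w\cdot(v_j\pm\eps e_j).\]
So $[v_j-\eps e_j,v_j+\eps e_j]$ is an edge of $R$ whose normal cone contains $D_j$. We take for $Q$ the Minkowski sum of the polytopes $\frac c{2\eps}R$ over all classes.
\end{pf}

\begin{lem}\label{mass}
Let $H\subseteq G$ be a closed subgroup with Haar probability measure $m$, and let $W$ be a finite dimensional orthogonal representation of $H$. If $\phi:\Po^n\to W$ is a locally bounded, translation invariant, and $H$ equivariant valuation of degree $1$, then there is a constant $C_\phi$ with $|\phi(x)|\le C_\phi\|x\|_m$ for all $x\in\X$.
\end{lem}

\begin{pf}
Let $\|x\|_m<M$ and choose $g_l\in H$ and $Q$ by Lemma \ref{dominate}. For any choice of signs, $x'=\frac1r\sum\pm g_lx$ satisfies $|x'|\le\Omega_1(Q)$. By Lemma \ref{summand}, $\phi(x')=\phi(R)-\phi(Q)$, where a translate of $R$ lies in $2Q$. Hence $|\phi(x')|\le C_\phi M$. Choosing the signs separately for each coordinate of $W$, we obtain $|\phi(x)|=\frac1r\sum|\phi(g_lx)|\le C_\phi M\dim W$.
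\end{pf}

The action of $G$ on $\Y$ is not continuous, but it is continuous modulo $\X$.

\begin{lem}\label{tilt}
For every $y\in\Y$ we have $\dist(gy-y,\X)\to0$ as $g\to\mathrm{id}$.
\end{lem}

\begin{pf}
Let $V$ be a finite set without three collinear points. Then $\Omega_1(\conv V)$ is the sum, over all pairs $\{p,q\}\subseteq V$, of the measures
\[y_{pq}=|p-q|\;\delta_{\R(p-q)}\otimes\Ha^{n-2}\big|\{v\in\Sn:v\cdot p=v\cdot q\ge v\cdot p_0\text{ for all }p_0\in V\}.\]
Suppose that $V'\to V$ and that rotations $\vartheta\to\mathrm{id}$ carry $\R(p-q)$ to $\R(p'-q')$. Then $\|y_{p'q'}-\vartheta y_{pq}\|\to0$ by dominated convergence, since for almost every $v\perp p-q$ none of the inequalities with $p_0\ne p,q$ is an equality.

We may assume that $y$ is the wall given by $\{v\perp e:v\cdot a_j\le0,\ 1\le j\le n-1\}$, where the $a_j$ are unit vectors forming a basis of $e^\perp$. Fix $\eta>0$. Let $V$ be the vertex set of the prism $P=\conv\{0,\eta a_1,\dots,\eta a_{n-1}\}+[0,e]$, and let $P_g$ be the convex hull of $V$ with $e$ replaced by $ge$. As $g\to\mathrm{id}$, the pairs contribute to $\Omega_1(P_g)-\Omega_1(P)$ as follows. Pairs not containing $e$ contribute $o(1)$. The pair $\{0,e\}$ contributes $gy-y+o(1)$. The pairs $\{\eta a_j,e\}$ are diagonals of faces of $P$, so $y_{pq}=0$ for them and they contribute $o(1)$. The pairs $\{e,e+\eta a_j\}$ contribute at most $C\eta+o(1)$ in norm. Thus $\limsup\dist(gy-y,\X)\le C\eta$.
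\end{pf}

Part (a) of the next lemma is in the spirit of de Bruijn's difference property \cite{dB}.

\begin{lem}\label{auto}
{\rm(a)} Let $\lambda$ be a bounded linear functional on $\Y$. If $g\mapsto\lambda(gx)$ is continuous for all $x\in\X$, then $g\mapsto\lambda(gy)$ is continuous for all $y\in\Y$.

{\rm(b)} Let $W$ be a finite dimensional $G$ invariant space of polynomials. Every bounded equivariant linear map $\Y\to W$ has the form $y\mapsto y*f$ with an $H_1$ invariant $f\in W$.
\end{lem}

\begin{pf}
(a) Let $\|\lambda\|\le1$, put $\Lambda(g)=\lambda(gy)$, and let $\Lambda^*$ be the upper semicontinuous envelope of this bounded function. Given $\eta>0$, Lemma \ref{tilt} provides, for every $\vartheta$ close to the identity, an $x\in\X$ such that
\[|\Lambda(g\vartheta)-\Lambda(g)-\lambda(gx)|\le\eta\qquad\text{for all }g\in G.\]
Since $\lambda(gx)$ is continuous in $g$, the same inequality holds for $\Lambda^*$. By subtraction, $\Lambda^*-\Lambda$ is continuous. This function is non-negative, and its infimum on every non-empty open set is zero, because $\Lambda$ and $\Lambda^*$ have the same supremum there. Hence $\Lambda=\Lambda^*$. The same argument applies to $-\lambda$.

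(b) On the walls belonging to the line $e_1$, the map is given by integration against a unique function in $L^\infty(\Sn\cap e_1^\perp,W)$. The stabilizer of the line acts transitively on $\Sn\cap e_1^\perp$. Averaging over it gives an equivariant representative of this function, and $f$ is its value at $e_n$. The other lines are covered by equivariance.
\end{pf}

\begin{theorem}\label{degone}
Let $W$ be as in Lemma \ref{auto}, and let $\phi:\Po^n\to W$ be a locally bounded, translation invariant, and $\SO(n)$ equivariant valuation of degree $1$. Then $\phi=\Omega_1*f$ for an $H_1$ invariant $f\in W$.
\end{theorem}

\begin{pf}
By Lemma \ref{mass} with $H=G$, we have $|\phi(x)|\le C_\phi\|x\|$ on $\X$. Extend $\phi$ coordinatewise to a bounded linear map $\lambda:\Y\to W$. Since $\lambda(gx)=g\phi(x)$ for $x\in\X$, Lemma \ref{auto} (a) applies to its coordinates. Therefore $y\mapsto\int_Gg^{-1}\lambda(gy)\,dg$ is well defined. It is a bounded equivariant extension of $\phi$, and Lemma \ref{auto} (b) finishes the proof.
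\end{pf}

We also need a vanishing result under less symmetry. Given $u\in\Sn$, call an orthonormal pair $(e,a)$ \emph{generic} if $u\cdot e\ne0$, $u\cdot a\ne0$, and $u\notin\spn\{e,a\}$. Call an $n$-simplex \emph{generic} if $(e,a)$ is generic whenever $e$ is the direction of an edge and $a$ is the normal of this edge in a $2$-face. The use of triangles below follows an idea of Schneider \cite{Sch96}.

\begin{prop}\label{odd}
Let $n\ge4$ be even. Let $\psi:\Po^n\to\R$ be a simple, locally bounded, translation invariant valuation of degree $1$ which is invariant under the rotations fixing $u$. Then $\psi$ vanishes on all generic simplices.
\end{prop}

\begin{pf}
Let $m$ be the Haar probability measure of the stabilizer of $u$. By Lemma \ref{mass} and the Hahn--Banach theorem, there is a linear functional $\lambda$ on $\{y:\|y\|_m<\infty\}$ with $|\lambda(y)|\le C_\psi\|y\|_m$ which agrees with $\psi$ on the elements of $\X$ in this space.

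Suppose that $y$ is carried by a single line $e$ with $0<|u\cdot e|<1$, and let $\rho^2=1-(u\cdot e)^2$. The distributions of $s=v\cdot u$ on $\Sn\cap e^\perp$ and on $\Sn$ have densities proportional to $\rho^{-1}(1-s^2/\rho^2)^{(n-4)/2}$, $|s|\le\rho$, and to $(1-s^2)^{(n-3)/2}$. Thus
\begin{equation}\label{slices}
\|y\|_m\le C(e)\lim_{\eps\to0}\,\sup_s\,\big(\text{mean of }y_e^\eps\text{ on the slice }\{v\in\Sn\cap e^\perp:v\cdot u=s\}\big),
\end{equation}
with $C(e)$ locally bounded. If $(e,a)$ is generic, then the proportion of a slice lying in the strip $\{|v\cdot a|\le\delta\}$ tends to $0$ with $\delta$, uniformly in $s$ and locally uniformly in $(e,a)$. Indeed, the slices are spheres of dimension $n-3\ge1$. The small ones stay away from $a^\perp$, and on the others $v\cdot a$ is an affine function with gradient bounded away from zero.

\emph{Step 1.} Let $y_{e,a}\in\Y$ be given by the function $\operatorname{sgn}(v\cdot a)$ on $\Sn\cap e^\perp$, and put $\gamma(e,a)=\lambda(y_{e,a})$. We claim that $\gamma$ is continuous at generic pairs. By (\ref{slices}), near such a pair $\gamma$ is bounded, and it is continuous in $a$ uniformly in $e$.

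Let $\Delta$ be a triangle in a plane $\Pi\not\ni u$ which has no edge orthogonal to $u$. Denote the directions and outer normals of its edges $F$ by $e_F$ and $a_F$. Then
\[0=\psi(\Delta)-\psi(-\Delta)=\sum_FV_1(F)\,\gamma(e_F,a_F).\]
The edge lengths are the coefficients of the linear relation between the three $a_F$, and $\gamma$ is odd in $a$. So on the pairs in $\Pi$ with $u\cdot e\ne0$, $\gamma$ is a linear function of $a$. Near a generic pair, rotating a pair in its own plane by an angle $\tau$ therefore changes $\gamma$ by $O(\tau)$.

Now let $(e',a')\to(e,a)$, and let $(e'',a'')$ arise from $(e,a)$ by such a rotation through a fixed small angle $\tau$. The plane $\spn\{e',e''\}$ tends to $\spn\{e,a\}$. Hence we can pass from $(e'',a'')$ to $(e',a')$ by changing the second vector by $o(1)$, rotating in this plane through $\tau+o(1)$, and again changing the second vector by $o(1)$. Thus $\limsup|\gamma(e',a')-\gamma(e,a)|=O(\tau)$, which proves the claim.

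\emph{Step 2.} Let $T$ be a generic simplex. By (V3), $2\psi(T)=\lambda(\Omega_1(T)-\Omega_1(-T))$. This is a linear combination of terms $\lambda(y)$, where $y$ is given by $1_A-1_{-A}$ and $A\subseteq e^\perp$ is a spherical simplex bounded by hyperplanes $a_j^\perp$ with $(e,a_j)$ generic.

The hemispherical transform has non-zero multipliers in all odd degrees \cite[Section 3.4]{Gro}. So every odd polynomial on $\Sn\cap e^\perp$ has the form $\int p(a)\operatorname{sgn}(v\cdot a)\,da$ with a polynomial $p$. It is the uniform limit of Riemann sums with generic nodes. Consequently, for every $\delta>0$ there is a finite combination $y'$ of elements $y_{e,a}$ with generic $(e,a)$ such that $|y'_e|\le2$ everywhere and $|y_e-y'_e|\le\delta$ outside the strips $\{|v\cdot a_j|\le\delta\}$. By (\ref{slices}), $\lambda(gy')\to\lambda(gy)$ as $\delta\to0$, uniformly for $g$ in a neighborhood of the identity. By Step 1, $g\mapsto\psi(gT)$ is therefore continuous at the identity.

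\emph{Step 3.} For any $n$-simplex $T$, the rotations $g$ with $gT$ generic form an open set of full measure. By Step 2 and triangulation, $\Psi(P)(gu)=\psi(g^{-1}P)$ defines a bounded measurable function $\Psi(P)$ on $\Sn$ for every polytope $P$. By Theorem \ref{degone} and Lemma \ref{reduce}, $\pi_k\Psi=\Omega_1*f$ with a reduced polynomial $f=\sum c_{jl}t^jz^{2l}$.

This valuation is simple. We evaluate it on polytopes in a hyperplane through the origin and at points of that hyperplane. The normal cones then contain the normal line of the hyperplane. Integrating along the half circles through this line shows that
\[\tilde f=\sum_{j,l}\Big(\int_{-\pi/2}^{\pi/2}\cos^{j+n-3}\theta\,d\theta\Big)c_{jl}\,t^jz^{2l}\]
is null in dimension $n-1\ge3$. By Lemma \ref{null}, $c_{jl}=0$ for $l\ge2$. As $f$ is reduced, it is zonal. Then $\tilde f$ is zonal, hence linear, and so $f=0$. Thus $\Psi(T)=0$ almost everywhere, and Step 2 gives $\psi(T)=0$ for generic $T$.
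\end{pf}

The last result of this section is the source of the regularity in Theorem \ref{main1}.

\begin{prop}\label{lone}
Let $f$ be a reduced $H_1$ invariant polynomial. Suppose that for every polytope $Q\subseteq B$ there is a point $u\in\Sn$ such that $(x*f)(u)\le1$ for all $x\in\X$ with $|x|\le\Omega_1(Q)$. Then $\|f\|_1\le C$.
\end{prop}

\begin{pf}
It suffices to show that $\langle p,f\rangle\le C$ for every $H_1$ invariant polynomial $p$ with $\|p\|_\infty\le1$. Let $W=\Ha_0^n\oplus\dots\oplus\Ha^n_k$ contain $f$ and $p$, and let $W_0$ be its $H_1$ invariant part. By Lemma \ref{reduce} and duality, $\Red^*p\in W_0$ and $\|\Red^*p\|_\infty\le C$.

Let $\sigma$ be a wall, normalized to have mass $1$. As $\sigma$ shrinks to $\bar\xi$, the form $\langle a,\sigma*b\rangle$ on $W_0$ tends to the inner product. So we can fix $\sigma$ and $a\in W_0$ with $\|a\|_\infty\le C$ and
\begin{equation}\label{dual}
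\langle a,\sigma*b\rangle=\langle p,\Red b\rangle\qquad\text{for all }b\in W_0.
\end{equation}
Let $(\vartheta_j)$ be equidistributed in $G$. For $w\in\Sn$ put
\[y_J=\frac1J\sum_{j=1}^J\vartheta_j\sigma,\qquad y_J^w=\frac1J\sum_{j=1}^Ja(\vartheta_j^{-1}w)\,\vartheta_j\sigma.\]
We claim that, as $J\to\infty$,
\begin{equation}\label{limits}
(y_J^w*f)(w)\to\langle p,f\rangle\qquad\text{and}\qquad\dist(y_J^w,\X)\to0.
\end{equation}
The first limit is $\langle a,\sigma*f\rangle$, which equals $\langle p,f\rangle$ by (\ref{dual}). For the second, let $\lambda$ be a functional on $\Y$ of norm at most $1$ which vanishes on $\X$. By Lemma \ref{tilt}, the functions $g\mapsto\lambda(g\sigma)$ are equicontinuous for all such $\lambda$. Hence $\lambda(y_J^w)\to\int a(g^{-1}w)\lambda(g\sigma)\,dg$ uniformly in $\lambda$. Define $\Lambda:\Y\to W$ by
\[\langle b,\Lambda y\rangle=\int_Gb(g^{-1}w)\lambda(gy)\,dg,\qquad b\in W.\]
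This map is bounded, equivariant, and zero on $\X$. By Lemma \ref{auto} (b), $\Lambda y=y*b_0$ with a null polynomial $b_0\in W_0$. The limit of $\lambda(y_J^w)$ is therefore $\langle a,\sigma*b_0\rangle=\langle p,\Red b_0\rangle=0$. By the Hahn--Banach theorem, this proves (\ref{limits}).

Let $0<\delta<1$ and choose $\rho>0$ such that $|f(w)-f(w')|\le\delta$ whenever $|w-w'|\le2\rho$. Choose a finite $\rho$-net $\{w_s\}$ in $\Sn$, and a continuous probability density $m$ on $G$ supported on rotations which move points by at most $\rho$. For large $J$ we have $\|y_J\|_m\le2$, and by (\ref{limits}) there are $x_s\in\X$ with
\[\sum_s\|x_s-y_J^{w_s}\|\le\|m\|_\infty^{-1}\le1,\qquad(x_s*f)(w_s)\ge\langle p,f\rangle-\delta.\]
The measure $y=\|a\|_\infty y_J+\sum_s|x_s-y_J^{w_s}|$ dominates all $|x_s|$, and $\|y\|,\|y\|_m\le C$. Take $g_l$ and $Q\subseteq CB$ from Lemma \ref{dominate}. The elements $x_s'=\frac1r\sum_lg_lx_s$ satisfy $|x_s'|\le\Omega_1(Q)$. After rescaling, the hypothesis gives a point $u$ with $(x_s'*f)(u)\le C$ for all $s$. For an index $s$ with $|u-w_s|\le\rho$ we conclude that
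\[C\ge\frac1r\sum_l(x_s*f)(g_l^{-1}u)\ge(x_s*f)(w_s)-\delta\|x_s\|\ge\langle p,f\rangle-C\delta.\]
\end{pf}

\section{Zonal Valuations on Polytopes}

We start with the dissection into prisms that goes back to Hadwiger (cf.\ \cite{Had,Kno2}). Fix $u\in\Sn$ and call a hyperplane \emph{vertical} if it is parallel to $u$. Let $\phi:\Po^n\to\R$ be a translation invariant valuation such that
\begin{equation}\label{vert}
\begin{array}{c}\phi\text{ vanishes on all polytopes in vertical hyperplanes}\\ \text{and on all prisms }D+[0,hu],\ D\subseteq u^\perp,\ h\ge0.\end{array}
\end{equation}
For a non-vertical linear hyperplane $L$ and a polytope $T\subseteq L$, let $\phi_L^\pm(T)$ be the value of $\phi$ on the convex hull of $T\pm hu$ and the projection $T|u^\perp$, where $h$ is large. By (\ref{vert}), this does not depend on $h$, and $\phi_L^\pm$ are simple translation invariant valuations in $L$. They inherit from $\phi$ its degree and local bounds from above or below. If $\phi$ is invariant under the rotations fixing $u$, then $\phi_L^\pm$ are invariant under the rotations of $L$ fixing $u|L$.

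\begin{lem}\label{prisms}
Assume {\rm(\ref{vert})}. If $\phi^\pm_{L(F)}(F)=0$ for all non-vertical $(n-1)$-faces $F$ of $P$, then $\phi(P)=0$.
\end{lem}

\begin{pf}
We may assume that $P|u^\perp$ has dimension $n-1$ and that $P$ lies in a high prism over this projection. Let $P^+$ be the part of the prism below the upper boundary of $P$, and $P^-$ the part above the lower boundary. Their union is the prism and their intersection is $P$, so $\phi(P)=\phi(P^+)+\phi(P^-)$. By (V1) and (\ref{vert}), $\phi(P^\pm)$ is the sum of the values $\phi^\pm_{L(F)}(F)$ over the upper or lower faces $F$, respectively.
\end{pf}

\begin{prop}\label{scalar}
Let $n\ge1$. A translation and $\SO(n)$ invariant valuation $\phi:\Po^n\to\R$ which is locally bounded below is a linear combination of $V_0,\dots,V_n$.
\end{prop}

\begin{pf}
For $n=1$ this holds because an additive function bounded below on an interval is linear. We proceed by induction. Subtracting a combination of intrinsic volumes, we may assume that $\phi$ is simple and vanishes on the unit cube. The induction hypothesis, applied to each factor, shows that $\phi$ vanishes on orthogonal products of lower dimensional polytopes. Hence $\phi(2T)=2\phi(T)$ for orthoschemes, and thus for all polytopes. By (V2), $\phi$ has degree $1$ and is homogeneous for all real $r\geq0$. We have to show that $\phi=0$.

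If $n$ is even, then $\phi$ is odd by (V3). Since $-\mathrm{id}\in\SO(n)$, it vanishes.

Let $n\ge5$ be odd. Condition (\ref{vert}) holds for every $u$. By (V3), the valuations $\phi_L^\pm$ are odd. Being locally bounded below, they are locally bounded. Given a simplex $T$, we can choose $u$ outside finitely many proper subspaces so that every facet $F$ of $T$ is non-vertical and generic in $L(F)$ with respect to the direction of $u|L(F)$. Proposition \ref{odd} and Lemma \ref{prisms} give $\phi(T)=0$. Hence $\phi=0$.

Finally, let $n=3$. By Sydler's theorem and homogeneity, $\phi$ is an $\R$-linear function of the Dehn invariant. So $\phi(P)=\sum_FV_1(F)f(\theta_F)$ with an additive $f:\R\to\R$ such that $f(\pi)=0$. For $0<\alpha<\pi/2$ put $\chi(\sin\alpha)=f(\alpha)\cot\alpha$, and let $\chi(1)=0$.

Every orthoscheme is similar to one with $|a_1|=\cot\alpha$, $|a_2|=\cot\alpha\cot\beta$, $|a_3|=\cot\beta$. Its dihedral angles at $a_1$ and $a_3$ are $\alpha$ and $\beta$. Its longest edge has length $\cot\gamma$ and angle $\frac\pi2-\gamma$, where $\sin\gamma=\sin\alpha\sin\beta$. The other angles are right angles. The value of $\phi$ on it is thus
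\begin{equation}\label{ortho}
\chi(\sin\alpha)+\chi(\sin\beta)-\chi(\sin\alpha\sin\beta).
\end{equation}
An orthoscheme is one of six which dissect a box, so $\phi$ is bounded on orthoschemes of bounded diameter. By Skof's theorem, applied to $\chi(e^{-a})$, we have $\chi=\mu+O(1)$ on $(\frac14,1)$, where $\mu(ab)=\mu(a)+\mu(b)$ for all $a,b>0$.

Put $D(a)=a\mu(a)$. From $f(\frac\pi2-\alpha)=-f(\alpha)$ we get $\sin^2\!\alpha\,\chi(\sin\alpha)+\cos^2\!\alpha\,\chi(\cos\alpha)=0$. Hence $D(c)+D(1-c)$ is bounded for $c\in[\frac13,\frac23]$, and
\[D(a)+D(b)-D(a+b)=(a+b)\Big(D\big(\tfrac a{a+b}\big)+D\big(\tfrac b{a+b}\big)\Big)\]
is bounded for $a,b\in[1,2]$. Comparing the pairs $(1+a,1+b)$ and $(1,1+a+b)$, we see that Skof's theorem applies to $D(1+\cdot)$ on $[0,1)$. So $D=A+O(1)$ on $[1,2)$, where $A$ is additive and, without loss of generality, $A(1)=0$.

Since $D(ab)=aD(b)+bD(a)$, the biadditive function $A(ab)-aA(b)-bA(a)$ is bounded on $[1,\frac43]^2$. It is therefore bilinear, and it vanishes at $a=1$. So $A$ is a derivation of $\R$, which we extend to $\mathbb C$. The function $f_0(\alpha)=-ie^{-i\alpha}A(e^{i\alpha})$ is additive and vanishes at $\pi$, and $f_0(\alpha)=A(\sin\alpha)/\cos\alpha$. On $[\frac12,1)$ we have $D(a)=\frac12D(2a)+O(1)=A(a)+O(1)$. Hence $f-f_0$ is bounded on $[\frac\pi6,\frac\pi4]$, so $f=f_0$ and $\chi(a)=A(a)/a$. Then (\ref{ortho}) vanishes, and $\phi=0$.
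\end{pf}

The next result reduces all degrees to degree $1$. It is a polytopal relative of the Klain type theorem for continuous zonal valuations in \cite{BHO}.

\begin{prop}\label{determine}
Let $i\ge1$, and let $\phi:\Po^n\to\R$ be a locally bounded, translation invariant valuation of degree $i$ which is invariant under the rotations fixing $u$. Suppose that
\begin{equation}\label{cond}
\lim_{r\to\infty,\,r\in\mathbb N}r^{1-i}\phi(rI+T)=0
\end{equation}
for every $(i-1)$-dimensional unit cube $I\subseteq u^\perp$ and every polytope $T$ orthogonal to $I$. Then $\phi=0$.
\end{prop}

\begin{pf}
The claim is trivial for $i=1$, and it follows from (V2) for $n<i$. Let $n\ge i\ge2$ and use induction on $n$. The restrictions of $\phi$ to vertical hyperplanes satisfy the hypotheses, so they vanish. By Proposition \ref{scalar}, $\phi(D+[0,hu])=c(h)V_{n-1}(D)$ for $D\subseteq u^\perp$. The function $c(h)-c(0)$ is additive and locally bounded, so $c(h)=c+c'h$. By homogeneity, $c=0$ unless $i=n-1$, and $c'=0$ unless $i=n$. In these two cases, (\ref{cond}) with a segment $T$ orthogonal or parallel to $u$, respectively, shows that the constant vanishes as well. Thus (\ref{vert}) holds.

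If $L=u^\perp$, then $\phi_L^\pm=0$. For any other non-vertical $L$, a cube $I\subseteq L$ which is orthogonal to $u|L$ is also orthogonal to $u$. The polytope that defines $\phi_L^\pm(rI+T)$ is then the sum of $rI$ and the polytope that defines $\phi_L^\pm(T)$, and the latter is orthogonal to $I$. So $\phi_L^\pm$ satisfy the hypotheses in $L$ for the axis $u|L$, and they vanish by induction. Lemma \ref{prisms} completes the proof.
\end{pf}

Let now $\phi$ be a locally bounded, translation invariant, and $\SO(n)$ equivariant valuation of degree $i$ with values in a finite dimensional space of polynomials. Applying Proposition \ref{determine} to $P\mapsto\phi(P)(u)$ for each $u$, we obtain
\begin{equation}\label{inj}
\phi^{U_i}=0\quad\Longrightarrow\quad\phi=0.
\end{equation}

\section{Proof of the Main Results}

In this section $n\ge3$, except in Lemma \ref{apriori}.

\medskip

\begin{pf}[Proof of Theorem \ref{main2}]
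The stated maps clearly have the required properties, and uniqueness follows from Lemma \ref{reduce}. For existence we may assume, by (V2), that $\phi$ has degree $i$. If $i=0$, then $\phi$ is constant and its value is $\SO(n)$ invariant. If $i=1$, we apply Theorem \ref{degone} and Lemma \ref{reduce}.

Let $i\ge2$. The valuation $\phi^{U_i}$ is locally bounded and has degree $1$. It is even $\mathrm O(U_i)$ equivariant, because a reflection of $U_i$ can be combined with the reflection in $e_1^\perp$, which maps $I$ to a translate. If $i=n$, then $\phi^{U_n}$ is a constant multiple of the length, and (\ref{inj}) gives $\phi=c_nV_n$.

If $i\le n-1$, then $\phi^{U_i}=\Omega_1*p$ by Theorem \ref{degone}. Averaging over the stabilizer of $(\R e_i,e_n)$ in $\mathrm O(U_i)$, we may assume that $p$ is a polynomial in $t$ and $u_i^2$. So $p$ is the restriction of an $H_i$ invariant polynomial $f$. By (\ref{product}) and (\ref{inj}), $\phi=\Omega_i*f$, and we take $f_i=\Red\pi_kf$.
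\end{pf}

For a map $\Phi:\Po^n\to\K^n$ let $\|\Phi\|=\sup\{\|h_{\Phi P}\|_\infty:P\subseteq B\}$. As in Dorrek's work \cite{Dor}, regularity comes from the inequality $\Box h_{\Phi P}\ge0$. Since the homogeneous components of $\Phi$ need not be convex body valued (see \cite{Dor}), we use a downward induction on the degree.

\begin{lem}\label{apriori}
Let $n\ge2$, and suppose that $\Phi:\Po^n\to\K^n$ is given by
\begin{equation}\label{poly}
h_{\Phi P}=c_0+\sum_{j=1}^{n-1}\Omega_j(P)*f_j+c_nV_n(P)
\end{equation}
with $H_j$ invariant polynomials $f_j$, where $f_1$ is reduced. Then
\[\|\Box f_1\|_1\le C\Big(\|\Phi\|+\sum_{j\ge2}\|\Box f_j\|_1\Big).\]
\end{lem}

\begin{pf}
Let $Q\subseteq B$ and let $x\in\X$ satisfy $|x|\le\Omega_1(Q)$. Choose $R$ with $\Omega_1(R)=\Omega_1(Q)-x$ by Lemma \ref{summand}. From $\Box h_{\Phi R}\ge0$ we obtain, at every point of $\Sn$,
\[x*\Box f_1\le|c_0|+\Omega_1(Q)*\Box f_1+\sum_{j\ge2}\Omega_j(2Q)*|\Box f_j|+|c_n|V_n(2Q).\]
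The right hand side does not depend on $x$. By (V2), the numbers $|c_0|$, $|c_n|$ and the mean value of $\Omega_1(Q)*\Box f_1$, which is that of $\Omega_1(Q)*f_1$, are at most $C\|\Phi\|$. So the mean value of the right hand side is at most $C(\|\Phi\|+\sum_{j\ge2}\|\Box f_j\|_1)$, and so is its value at some point $u$. As $\Box f_1$ is reduced, the claim follows from Proposition \ref{lone}.
\end{pf}

\begin{lem}\label{allest}
If $\Phi:\Po^n\to\K^n$ is given by {\rm(\ref{poly})} with reduced polynomials $f_j$, then $\|\Box f_j\|_1\le C\|\Phi\|$ for all $j$, and the Lipschitz constant of $f_{n-1}$ is at most $C\|\Phi\|$.
\end{lem}

\begin{pf}
Let $p_1=f_1$. For $j\ge2$, apply Lemma \ref{reduce} in $U_j$, with degree $1$, to $f_j|_{\Sp(U_j)}$. By the construction in that lemma, the result is again a polynomial in $t$ and $u_j^2$. Let $p_j$ be its $H_j$ invariant extension. By (\ref{product}) and (\ref{inj}), $p_j-f_j$ is null. So (\ref{poly}) also holds with the $p_j$, and $f_j=\Red p_j$.

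For $i\le j$ let $M_{ij}$ be the $L^1(\Sp(U_i))$ norm of $\Box(p_j|_{\Sp(U_i)})$, where $\Box$ is the operator of the sphere $\Sp(U_i)$. We first show that
\begin{equation}\label{lift}
M_{ij}\le CM_{jj}.
\end{equation}
Let $i<j$ and extend $p_j$ to a $1$-homogeneous function. On such functions, $\Box$ is a multiple of the Euclidean Laplacian. The extension depends on $u_i,\dots,u_j$ only through $z=|(u_i,\dots,u_j)|$, and hence
\[\Delta_{U_i}p_j=\Delta_{U_j}p_j+\frac{j-i}z\,\partial_zp_j.\]
Integration of such functions over $\Sp(U_i)$ amounts to integration over $\Sp(U_j)$ with a constant multiple of the weight $z^{j-i}$. Since $j-i\ge1$ and $p_j$ is centered on $\Sp(U_j)$, (\ref{lift}) follows from (\ref{elliptic}).

Next, $h_\Phi^{U_i}(T)$ is a limit of support functions restricted to $U_i$. It is therefore the support function of a convex body $\Psi T\subseteq U_i$, and $\|\Psi\|\le C\|\Phi\|$ by (V2). By (\ref{product}), $\Psi$ has the form (\ref{poly}) in $U_i$, with $p_j|_{\Sp(U_i)}$ in degree $j-i+1$. Lemma \ref{apriori} and (\ref{lift}) yield
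\[M_{ii}\le C\Big(\|\Phi\|+\sum_{j>i}M_{jj}\Big).\]
By downward induction, $M_{ii}\le C\|\Phi\|$ for all $i$. Hence $\|\Box f_j\|_1=\|\Red\Box p_j\|_1\le CM_{1j}\le C\|\Phi\|$. Finally, $\Sp(U_{n-1})$ is a meridian circle. By (\ref{elliptic}) on this circle, the zonal function $p_{n-1}$ and its gradient are bounded by $C\|\Phi\|$. The same then holds for $f_{n-1}=p_{n-1}-\pi_1p_{n-1}$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{main1}]
The Steiner point is Minkowski additive and rigid motion equivariant. So $P\mapsto s(\Phi P)$ is a translation invariant and equivariant valuation with values in $\R^n\cong\Ha_1^n$. If $\Phi$ is locally bounded, it vanishes by Theorem \ref{main2}. In general, we replace $\Phi P$ by $\Phi P-s(\Phi P)$.

The valuation $P\mapsto V_1(\Phi P)$ is non-negative and rigid motion invariant. By Proposition \ref{scalar}, it is locally bounded. Since $\Phi P$ contains the origin and has diameter at most $V_1(\Phi P)$, the map $\Phi$ is locally bounded.

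Let $\chi_m$ be the probability density on $\SO(n)$ proportional to $(n+\operatorname{tr}g)^m$, and put
\[h_{\Phi_mP}=\int_{\SO(n)}\chi_m(g)\,h_{g\Phi P}\,dg.\]
The $\chi_m$ are polynomial class functions and form an approximate identity. So each $\Phi_m$ is a translation invariant and $\SO(n)$ equivariant Minkowski valuation whose support functions are polynomials of degree at most $m$. Moreover, $\|\Phi_m\|\le\|\Phi\|$ and $\Phi_mP\to\Phi P$.

By Theorem \ref{main2}, $\Phi_m$ has the form (\ref{poly}) with reduced polynomials $f_{j,m}$, and by (V2) the constants are bounded in $m$. By Lemma \ref{allest} and (\ref{elliptic}), the $f_{j,m}$ are bounded in $W^{1,1}(\Sn)$. Along a subsequence, the constants converge and the $f_{j,m}$ converge in $L^1$ to reduced $H_j$ invariant functions $f_j$. This proves (\ref{mainform}). The bounds of Lemma \ref{allest} show that $\Box f_j$ is a finite measure and that $f_{n-1}$ is Lipschitz.

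The mean value of (\ref{mainform}) is non-negative. Taking a point or a large cube for $P$ gives $c_0,c_n\ge0$. Uniqueness follows by comparing degrees and applying Lemma \ref{reduce}.
\end{pf}

\begin{pf}[Proof of Corollary \ref{maincor}]
We first check that $\Omega_i$ is weakly continuous on $\Po^n$. Let $\Pi_E$ be the orthogonal projection onto $E$. The image of $\Omega_i(P)$ on $\Sn$ is a multiple of $S_i(P,\cdot)$ and hence weakly continuous in $P$. By \cite[Theorem 2.3]{HS}, so is the image of the matrix valued measure $\Pi_E\,d\Omega_i(P)(E,v)$. (For $i=n-1$ there is nothing to prove.)

Let $P_j\to P$ in $\Po^n$, and let $\Omega$ be a weak limit point of $\Omega_i(P_j)$. Then $\Omega$ has the same two images as $\Omega_i(P)$. The latter measure is concentrated on the graph of a Borel map $v\mapsto E(v)$. In the Hilbert--Schmidt norm we get
\[\int|\Pi_E-\Pi_{E(v)}|^2\,d\Omega(E,v)=\int\big(2i-2\operatorname{tr}(\Pi_E\Pi_{E(v)})\big)\,d\Omega(E,v)=0,\]
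so $\Omega=\Omega_i(P)$. It follows that (\ref{mainform}) is continuous as a map into $L^1(\Sn)$. For bounded sequences of support functions, convergence in $L^1$ implies uniform convergence. This proves the first claim. If all $f_i$ are zonal, then the same reasoning with the weak continuity of $S_i$ on $\K^n$ gives a continuous extension.

Conversely, suppose that a continuous extension exists, and let $i\le n-2$. By (V2), $\phi=\Omega_i*\pi_kf_i$ extends continuously, and hence so does $\phi^{U_i}$. The extension of $\phi^{U_i}$ is continuous and Minkowski additive. We now argue as Schneider does in \cite{Sch74}. The extension commutes with integration over $\SO(U_i)$, and therefore with the projections onto spherical harmonics. By Schur's lemma it multiplies each harmonic component of $h_T$ by a constant. This constant is zero for degree $1$ and for all large degrees. Thus $\phi^{U_i}=\Omega_1*p$ with a zonal polynomial $p$. Extending $p$ zonally to $\Sn$, we obtain from (\ref{inj}) and Lemma \ref{reduce} that $\pi_kf_i=p-\pi_1p$. So all $\pi_kf_i$ are zonal, and so is $f_i$. Finally, $f_{n-1}$ is zonal because $H_{n-1}=\SO(n-1)$.
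\end{pf}

We conclude with the examples announced in the introduction.

\begin{itemize}
\item[(a)] If $L$ is an $H_i$ invariant convex body, then $\Omega_i(P)*h_L$ is a support function for every $P$. Every smooth function becomes a support function when a large constant is added. So, up to such a constant, every smooth reduced $H_i$ invariant function occurs in Theorem \ref{main1}.
\item[(b)] The example with unit balls of direction spaces corresponds to $h_L=z$. For $i\le n-2$ this is not a quadratic form on the parallels. Its reduced part (defined by continuity of $\Red$) is therefore not zonal, and the valuation is not covered by Theorem \ref{thmSW}.
\item[(c)] For $\Phi P=P-s(P)$, the measure $\Box f_1$ has an atom at $e_n$, and $f_1$ is a multiple of Berg's function, which is unbounded.
\item[(d)] Let $\alpha:\R\to\R$ be additive but not linear, and let $\Phi P$ be the point $\sum_v\alpha(S_{n-1}(P,\{v\}))\,v$. This is a translation invariant and $\SO(n)$ equivariant Minkowski valuation, and it is non-zero on suitable prisms over right triangles. Hence the Steiner point cannot be omitted in (\ref{mainform}).
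\end{itemize}

\end{document}
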